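\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sh}{Sh}
\newcommand{\done}{\hfill$\Box$\medskip}

\title{Positive association at large scales for random sequential adsorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider hard particles of arbitrary bounded shapes, deposited by random sequential adsorption up to a finite time, on a lattice or in the continuum and in any dimension. The FKG inequality is false for such models. We prove that it is restored at large scales: it holds up to an error that vanishes with the revealment of either event. The proof rests on a correlation inequality for Gibbs point processes with interactions of any sign. For planar models with square symmetry, we show that crossing events are asymptotically positively associated at all times, that the percolation transition is sharp, and that at the critical time the box-crossing property holds and neither phase percolates. For needles of any length on the square lattice, the critical time is finite.
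\end{abstract}

\section{Introduction}

In random sequential adsorption (RSA), particles land one after another at random places, and each stays for ever unless it overlaps a particle already present. The connectivity of the deposit has long been studied by simulation, notably for discs, dimers and longer needles; see Section VI of \cite{Ev}, and \cite{SBT}. The evidence is that at large scales it behaves like independent percolation.

Penrose and Rosoman \cite{PR}, and then Daniels and Penrose \cite{DP}, proved results of this kind for the even phase of RSA on $\Z^2$ with nearest-neighbour exclusion. That model satisfies the Harris--FKG inequality \cite{PS}, because its exclusion graph is bipartite. For the particles themselves the inequality fails at once, since two overlapping positions cannot both be filled. Thus the basic tool of percolation theory is missing for discs, dimers and needles.

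Our main result is that the inequality reappears at large scales. To see why, imagine that particles are added and removed in equilibrium. Over a very short time, the few changes that occur are mostly far apart, and act like independent switches. A critical connection event is so sensitive that it forgets its initial state within such a time. Its correlations are therefore governed by the independent switches, and the repulsion is only a correction. Theorem \ref{thgibbs} makes this precise for general Gibbs processes. It also gives approximate positive association for lattice systems such as high-temperature antiferromagnets and spin glasses (Theorem \ref{thspin}).

We then describe the percolation transition of planar RSA. The general crossing theorem of K\"ohler-Schindler and Tassion \cite{KT} and the continuity criterion of Baldasso \cite{Bal} both assume positive association. Without it, Beffara and Gayet \cite{BG} prove box-crossing for self-dual models close to a product measure, Muirhead, Rivera and Vanneuville \cite{MRV} locate the transition for planar Gaussian fields, and Klausen and Kravitz \cite{KK} exclude coexistence in a half-plane. The models treated here are neither self-dual nor perturbative. They also lack finite energy in the form usually needed to join paths, since a gap between two clusters may be too small to hold a particle.

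We use several known ideas. Theorem \ref{thgibbs} is in the spirit of the Helffer--Sj\"ostrand formula \cite{HS}, and commutation relations like (\ref{comm}) were used to bound spectral gaps in \cite{KL,BCDP}. The link between revealment and noise sensitivity comes from \cite{BKS,SS}. As in \cite{PR}, the factorial rarity of long chains of arrivals pays for local modifications. Joining paths by local modification is familiar from slab percolation \cite{DST}.

\section{Statement of results}

A \emph{cell} is a closed unit cube centred at a point of $\Z^d$, and is identified with its centre. Positions are allotted to cells by means of the corresponding half-open cubes.

A model consists of a standard Borel space of \emph{particles}, a measure $\lambda$ on it, and a symmetric relation of \emph{overlap}. Each particle has a position in $\R^d$ and a \emph{grain}, which is a compact convex set within distance $1$ of the position. All these data are measurable. We assume that:
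\begin{itemize}
\item each particle overlaps itself, and overlapping particles have positions at most $1$ apart;
\item for some $N$, the particles in any one cell have $\lambda$-measure at most $N$, and include at most $N$ that are pairwise non-overlapping.
\end{itemize}
After a change of scale, this covers hard bodies of any shapes with diameters bounded above and inradii bounded below. The grains serve only to define connectivity.

The \emph{arrivals} form a Poisson process $\xi$ of pairs (particle, time), with intensity $\lambda\otimes\mathrm{Leb}$. An arrival is \emph{accepted} unless it overlaps an earlier accepted one. Let $O_t$ be the union of the grains accepted by time $t<\infty$. Its points are \emph{occupied} and the others are \emph{vacant}. Let $\pi_t(n)$ be the supremum, over all cells, of the probability that an occupied path runs from the cell to distance $n$. Define $\pi^*_t(n)$ in the same way for vacant paths.

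A function $f$ is \emph{local} if it is a bounded function of the set of particles accepted by time $t$ in some finite set of cells. Consider randomized algorithms that determine $f$ by inspecting the accepted particles in these cells, one cell at a time. The \emph{revealment} $\delta(f)$ is the infimum, over such algorithms, of the largest probability that a given cell is inspected.

\begin{theo}\label{thfkg}
There is a constant $C=C(d,N,t)$ such that all increasing local functions $f,g$ satisfy
\[
\Cov(f,g)\ \ge\ -C\,\big(\delta(f)\,\delta(g)\big)^{1/5}\sqrt{\Var f\,\Var g}.
\]
\end{theo}

Since $\delta(g)\le1$, only one of the two functions need have small revealment. For example, let $A$ be the event that compact sets $I,J$ at distance at least $n$ are joined by an occupied path in a given compact region. Choose $s$ uniformly in $(0,n)$, and explore the occupied clusters of the region that meet the set $\{\dist(\cdot,I)=s\}$. A cell is inspected only if it lies within distance $\sqrt n+C$ of this set, or an occupied path runs from a nearby cell to distance $\sqrt n$. Hence
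\begin{equation}\label{reveal}
\delta(\1_A)\le C\big(n^{-1/2}+\pi_t(\sqrt n)\big).
\end{equation}
The same holds for vacant paths, with $\pi^*_t$. So in any dimension, whenever $\pi_t(n)\to0$, we have $P[A\cap B]\ge P[A]P[B]-o(1)$ uniformly over all increasing local events $B$.

For $d\ge3$ we do not determine whether $\pi_t(n)\to0$ at the critical time. In the plane no such hypothesis is needed. A \emph{quad of width $n$} is a polygon whose boundary is divided into four arcs, with opposite arcs at distance at least $n$. We say that the occupied (vacant) phase is \emph{subcritical} if $\pi_t(n)$ (respectively $\pi^*_t(n)$) decays exponentially.

\begin{theo}\label{thplane}
Let $d=2$, and suppose that the model is invariant under the symmetries of $\Z^2$.

(a) For each $t$ there are $c,C>0$ such that, if $A$ is the event of an occupied crossing of a quad of width $n$ and $B$ is any increasing local event, then
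\[
P[A\cap B]\ge P[A]P[B]-Cn^{-c}.
\]

(b) There is $t_c\in(0,\infty]$ such that the occupied phase is subcritical for $t<t_c$. For $t>t_c$ the vacant phase is subcritical, and $O_t$ almost surely has an unbounded component.

(c) Suppose $t=t_c<\infty$. For every $\rho>0$, the probability of an occupied horizontal crossing of $[0,\rho n]\times[0,n]$ is bounded away from $0$ and $1$ as $n\to\infty$. Moreover $\pi_t(n)+\pi_t^*(n)\le Cn^{-c}$, so neither phase percolates.
\end{theo}

For discs, the grain is a concentric disc. If its radius exceeds the diameter of the hard disc by $\eps>0$, then $O_t$ contains the $\eps$-discs about all arrivals, accepted or not. So $t_c<\infty$, by comparison with the Boolean model.

A \emph{needle} of length $k$, or $k$-mer, is a set of $k$ consecutive sites in a row or column of $\Z^2$. Each needle arrives at rate $1$, and needles overlap if they share a site. The grain is the convex hull of the discs of radius $1/2$ about the sites, so that connectivity is the usual nearest-neighbour one. Rescaling by $1/k$ puts this model in the setting of Theorem \ref{thplane}.

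\begin{theo}\label{thneedle}
For needles of any length $k\ge2$, we have $t_c<\infty$.
\end{theo}

Kondrat, Koza and Brzeski \cite{KKB} showed that all clusters percolate in a jammed configuration of needles. Theorem \ref{thneedle} says that on the infinite lattice percolation sets in at a finite time.

Theorem \ref{thfkg} is proved in Sections \ref{secineq} and \ref{secenergy}, Theorem \ref{thplane} in Sections \ref{secdual} to \ref{secrsw}, and Theorem \ref{thneedle} in Section \ref{secneedle}.

\section{A correlation inequality}\label{secineq}

Let $\X$ be a standard Borel space with a finite measure $dx$. Let $\eta$ be a point process on $\X$ with a bounded number of points, and with density $p$ relative to the Poisson process. We write $\eta\pm x$ for the addition or removal of a point. Assume that $p(\eta+x)=r(x,\eta)p(\eta)$ for a bounded function $r$, and put
\[
M:=\sup_{x,\eta:\ p(\eta+x)>0}\ \int|r(y,\eta+x)-r(y,\eta)|\,dy.
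\]
The Mecke formula \cite{LP} gives
\begin{equation}\label{gnz}
E\sum_{x\in\eta}u(\eta-x,x)=E\int u(\eta,x)\,r(x,\eta)\,dx.
\end{equation}
Denote either side by $\int u\,d\nu$, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\nu)$. Define
\[
\nabla f(\eta,x):=f(\eta+x)-f(\eta),\qquad
\|f\|_{-1}:=\sup\{\Cov(f,h):\|\nabla h\|\le1\}.
\]
Thus $\|f\|_{-1}^2$ is the time integral of the autocovariance of $f$ under the dynamics in which points are born at rate $r$ and die at rate $1$.

\begin{theo}\label{thgibbs}
If $f$ and $g$ are bounded and increasing, then
\[
\Cov(f,g)\ \ge\ -M(1+M)\,\|f\|_{-1}\|g\|_{-1}.
\]
\end{theo}

\noindent{\bf Proof.}
By (\ref{gnz}), the operator $L:=\nabla^*\nabla$ is given by
\[
Lf(\eta)=\sum_{y\in\eta}[f(\eta)-f(\eta-y)]-\int r(y,\eta)[f(\eta+y)-f(\eta)]\,dy.
\]
Define bounded operators on $L^2(\nu)$ by
\begin{align*}
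L_0u(\eta,x)&:=u(\eta,x)+\sum_{y\in\eta}[u(\eta,x)-u(\eta-y,x)]\\
&\qquad-\int r(y,\eta+x)[u(\eta+y,x)-u(\eta,x)]\,dy,\\
Ku(\eta,x)&:=\int[r(y,\eta)-r(y,\eta+x)]\,u(\eta,y)\,dy.
\end{align*}
For fixed $x$, the operator $1-L_0$ generates a birth and death process that is reversible for the density $p(\cdot+x)$. So $L_0$ is self-adjoint, $L_0\ge1$, and $L_0^{-1}=\int_0^\infty e^{-sL_0}ds$ preserves positivity. The expression $r(x,\eta)[r(y,\eta)-r(y,\eta+x)]$ is symmetric in $x$ and $y$. So $K$ is self-adjoint, and $\|K\|\le M$ by Schur's test.

Subtract $Lf(\eta)$ from $Lf(\eta+x)$, and use the identity
\[
\nabla f(\eta+x,y)=\nabla f(\eta,y)+\nabla f(\eta+y,x)-\nabla f(\eta,x).
\]
This gives
\begin{equation}\label{comm}
\nabla L=(L_0+K)\nabla.
\end{equation}

From any state, the dynamics is empty at time $1$ with probability bounded below, so $L$ is invertible on centred functions. Put $u:=\nabla L^{-1}(f-Ef)$ and $v:=\nabla L^{-1}(g-Eg)$. Then $\Cov(f,h)=\langle u,\nabla h\rangle$ for all $h$, so $\|u\|=\|f\|_{-1}$, and likewise $\|v\|=\|g\|_{-1}$. By (\ref{comm}), $\nabla f=(L_0+K)u$ and $\nabla g=(L_0+K)v$. In particular $\Cov(f,g)=\langle u,(L_0+K)v\rangle$, and therefore
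\begin{equation}\label{ident}
\langle\nabla f,L_0^{-1}\nabla g\rangle=\Cov(f,g)+\langle u,Kv\rangle+\langle Ku,L_0^{-1}Kv\rangle.
\end{equation}
The left side is nonnegative, because $\nabla f$ and $\nabla g$ are. The last two terms have sum at most $(M+M^2)\|u\|\|v\|$.
\done

We record an application to lattice systems, which is not needed later. Let $\X$ be a finite graph with degrees at most $\Delta$, carrying counting measure. Suppose that $r(x,\eta)\le\Lambda$ vanishes if $x\in\eta$ and otherwise depends only on the neighbours of $x$, and that $m_x:=P[x\in\eta]\ge1/\Lambda$. Let $\mu_x$ be the law of $\eta-x$ given $x\in\eta$. Suppose that the law of $\eta$ and each $\mu_x$ satisfy the logarithmic Sobolev inequality $\mathrm{Ent}(h^2)\le\kappa\|\nabla h\|^2$, each with its own measure $\nu$. This holds uniformly in the volume for finite-range spin systems on $\Z^d$ under the Dobrushin--Shlosman mixing condition \cite{SZ}, and so at high temperature, whatever the signs of the couplings. Revealment is now defined with sites in place of cells.

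\begin{theo}\label{thspin}
There is $C=C(\Delta,\Lambda,\kappa)$ such that all increasing $f,g$ with values in $[0,1]$ satisfy
\[
\Cov(f,g)\ge-C\big[\log(2/\delta(f))\,\log(2/\delta(g))\big]^{-1/2}.
\]
\end{theo}

\noindent{\bf Proof.}
As $M\le(\Delta+1)\Lambda$, it suffices to show that $\|f\|^2_{-1}\le C/\log(2/\delta)$ whenever $f$ is determined by inspecting a set $T$ with $P[x\in T]\le\delta$ for all $x$.

We first adapt an argument from \cite{OS}. The variable $Z_x:=\1\{x\in\eta\}-r(x,\eta)$ has mean zero given the other sites. Neither $f\1\{x\notin T\}$ nor the course of the algorithm before it inspects $x$ depends on the state of $x$. Hence
\[
I_x:=E[r(x,\eta)\nabla f(\eta,x)]=E[fZ_x]=E[fZ_x\1\{x\in T\}],
\]
and the variables $Z_x\1\{x\in T\}$ are orthogonal for distinct non-adjacent sites. By Cauchy--Schwarz, $\sum I_x^2\le(C\delta\sum I_x^2)^{1/2}$. So $\sum I_x^2\le C\delta$.

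Let $\sigma$ be the spectral measure of $\nabla f$ for $L_0$, and put $\psi(s):=\|e^{-sL_0}\nabla f\|^2$. The operator $L$ has spectral gap at least $2/\kappa$, so (\ref{ident}) with $g=f$ gives $\int a^{-1}\sigma(da)\le C$. Hence $\psi(1)\le C$. By hypercontractivity \cite{DS}, the time-one semigroup for $\mu_x$ is a contraction from $L^q$ to $L^2$, for some $q=q(\kappa)<2$. Interpolating between $L^1$ and $L^2$, and applying H\"older's inequality to the sum over $x$, we obtain
\[
\psi(2)\le C\Big(\sum I_x^2\Big)^\theta\psi(1)^{1-\theta}\le C\delta^\theta
\]
for some $\theta=\theta(\kappa)>0$. Thus for every $b\ge1$,
\[
\|L_0^{-1}\nabla f\|^2=\int a^{-2}\sigma(da)\le Ce^{4b}\delta^\theta+C/b,
\]
and the best choice of $b$ gives the bound $C/\log(2/\delta)$.

Finally let $u$ be as above and $w:=\nabla L^{-2}(f-Ef)$. Then $u=(L_0+K)w$ and $\|w\|\le C\|u\|$, so
\[
\|u\|^2=\langle w,\nabla f\rangle=\langle u-Kw,L_0^{-1}\nabla f\rangle\le C\|u\|\,\|L_0^{-1}\nabla f\|.
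\]
This gives the required bound on $\|f\|_{-1}=\|u\|$.
\done

\section{Comparison of energies}\label{secenergy}

We return to RSA. A \emph{chain} is a sequence of arrivals with monotone times, each overlapping the next. Whether an arrival is accepted is determined by the chains leading back in time from it, and these are almost surely finite. So if we allow arrivals only in a large bounded \emph{window}, the process in a fixed region converges in total variation as the window grows. In this section we work in a window. Constants depend only on $d$, $N$ and an upper bound for $t$.

Let $\X$ be the set of pairs (particle in the window, time in $[0,t]$), with measure $dx=\lambda\otimes\mathrm{Leb}$. Let $\eta=\eta(\xi)$ be the set of accepted arrivals, \emph{with their times}. The \emph{shadow} $\Sh(\zeta)$ of $\zeta\subset\X$ is the set of points that overlap an earlier point of $\zeta$, and $|\Sh(\zeta)|$ is its measure.

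\begin{lemm}\label{lemgibbs}
(i) The process $\eta$ is of the kind considered in Theorem \ref{thgibbs}, with $r\le\Lambda\le C$ and $M\le C$. The value $r(x,\eta)$ depends only on the points of $\eta$ within distance $2$ of $x$, and vanishes if one of them overlaps $x$.

(ii) Given $\eta$, the rejected arrivals form a Poisson process on $\Sh(\eta)$.

(iii) Given $\eta$, the probability that some chain of $j$ arrivals has an end within distance $2$ of a given cell is at most $\eps_j:=C^{j+1}/\lfloor j/2\rfloor!$.
\end{lemm}

\noindent{\bf Proof.}
Let $\zeta$ consist of pairwise non-overlapping points. By induction in time, $\eta(\xi)=\zeta$ if and only if $\zeta\subset\xi\subset\zeta\cup\Sh(\zeta)$. By the multivariate Mecke formula, (ii) holds, and the density of $\eta$ at such $\zeta$ is proportional to $\exp|\Sh(\zeta)|$. Thus $r(x,\eta)=\exp|\Sh(x)\setminus\Sh(\eta)|$ when $x$ overlaps no point of $\eta$, which gives (i).

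At least one of any two consecutive members of a chain is rejected. So a chain as in (iii) contains $i=\lfloor j/2\rfloor$ rejected arrivals with monotone times, starting within distance $3$ of the cell and with steps of length at most $2$. By (ii), the conditional mean number of such sequences is at most $C^{i+1}/i!$.
\done

The next result compares the effect of an extra arrival, which can set off a cascade, with the effect of inserting a single particle.

\begin{prop}\label{propenergy}
For every bounded $h$,
\[
E\int\big[h(\eta(\xi+x))-h(\eta(\xi))\big]^2dx\le C\|\nabla h\|^2.
\]
\end{prop}

\noindent{\bf Proof.}
Let $a<\infty$ be the left side, and let $a_z$ be the contribution of the points $x$ in the cell $z$. Let $Q(z,j)$ be the cube of $(2j+1)^d$ cells centred at $z$, and put
\[
\phi_{z,j}:=h-E[h\mid\eta\text{ outside }Q(z,j)],\qquad v_{z,j}:=E[\phi_{z,j}^2].
\]

Let $x$ be in the cell $z$, and suppose that $\eta':=\eta(\xi+x)$ differs from $\eta$. Then $x\in\eta'$, and every other point of $\eta\triangle\eta'$ overlaps an earlier point of $\eta\triangle\eta'$. Let $J$ be the greatest number of further arrivals in a chain that starts at $x$ and has increasing times. If $J=j$, then $\eta$ and $\eta'$ agree outside $Q(z,j)$, so
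\[
[h(\eta')-h(\eta)]^2\le2\phi_{z,j}(\eta)^2+2\phi_{z,j}(\eta')^2.
\]
We bound the contribution of the first term by Lemma \ref{lemgibbs}(iii). For the second, the Mecke formula replaces $\xi+x$ by $\xi$, and the integral over $x$ by a sum over the at most $N$ accepted points in $z$. Then Lemma \ref{lemgibbs}(iii) applies again. Hence
\begin{equation}\label{e1}
a_z\le C\sum_{j\ge0}\eps_jv_{z,j}.
\end{equation}

We bound $v_{z,j}$ in two ways. First, it is at most $E[(h(\eta)-h(\eta\setminus Q(z,j)))^2]$. The number of points in $Q(z,j)$ is bounded in terms of $j$. Removing them one at a time, and using Cauchy--Schwarz and repeated applications of (\ref{gnz}), we obtain
\begin{equation}\label{e2}
v_{z,j}\le C_j\int\1\{x\in Q(z,j)\}(\nabla h)^2\,d\nu.
\end{equation}

Second, let $\tilde h:=E[h\mid\xi\text{ outside }Q(z,j+1)]$. The part of $\Sh(\eta)$ outside $Q(z,j+1)$ is determined by $\eta$ outside $Q(z,j)$. By Lemma \ref{lemgibbs}(ii), the same is therefore true of $E[\tilde h\mid\eta]$. By Jensen's inequality and the Poincar\'e inequality for Poisson processes \cite{LP},
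\begin{equation}\label{e3}
v_{z,j}\le E\big[(h-E[\tilde h\mid\eta])^2\big]\le E[(h-\tilde h)^2]\le\sum_{z'\in Q(z,j+1)}a_{z'}.
\end{equation}

Sum (\ref{e1}) over $z$, using (\ref{e2}) for $j\le j_0$ and (\ref{e3}) for $j>j_0$. We get
\[
a\le C(j_0)\|\nabla h\|^2+Ca\sum_{j>j_0}\eps_j(2j+3)^d.
\]
For large $j_0$ the last term is at most $a/2$.
\done

\begin{prop}\label{propneg}
Every local $f$ satisfies $\|f\|_{-1}^2\le C\delta(f)^{2/5}\Var f$.
\end{prop}

\noindent{\bf Proof.}
Take an algorithm for $f$ that inspects each cell with probability at most $\delta$. We turn it into one that queries $\xi$ cell by cell. To find the accepted particles in a cell, it follows all chains leading back in time from that cell. A cell $z$ is then queried only if a cell of $Q(z,j+2)$ is inspected, or a chain of $j$ arrivals has an end within distance $1$ of $z$. Taking $j=\lceil\log(1/\delta)\rceil$, we see that each cell is queried with probability at most $\delta':=\min(1,C\delta^{4/5})$.

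The restrictions of $\xi$ to the cells are independent. Let $f=\sum_Sf_S$ be the corresponding Efron--Stein decomposition, and put $f_k:=\sum_{|S|=k}f_S$. We recall the argument of \cite{SS}. Let $T$ be the set of queried cells, and $\mathcal T$ the information held when the algorithm stops. Given $\mathcal T$, the terms of $f_k$ with $S\cap T=\emptyset$ are orthogonal to each other, to the constants and to the remaining terms. So for $k\ge1$,
\[
E\big[E[f_k\mid\mathcal T]^2\big]\le\sum_{|S|=k}P[S\cap T\ne\emptyset]\,E[f_S^2]\le k\delta'E[f_k^2].
\]
Since $E[f_k^2]=\Cov(f,E[f_k\mid\mathcal T])$, it follows that $E[f_k^2]\le k\delta'\Var f$. Splitting the sum at $k=1/\sqrt{\delta'}$ gives $\sum_{k\ge1}E[f_k^2]/k\le2\sqrt{\delta'}\Var f$.

For bounded $h=h(\eta)$, the Poincar\'e inequality and Proposition \ref{propenergy} give
\[
\sum_kkE[h_k^2]=\sum_zE\Var(h\mid\xi\text{ outside }z)\le C\|\nabla h\|^2.
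\]
Now apply Cauchy--Schwarz to $\Cov(f,h)=\sum_{k\ge1}E[f_kh_k]$.
\done

\noindent{\bf Proof of Theorem \ref{thfkg}.}
In a window, the result follows from Theorem \ref{thgibbs}, Lemma \ref{lemgibbs}(i) and Proposition \ref{propneg}. As the window grows, the covariances and the inspection probabilities of any fixed algorithm converge.
\done

\section{Duality}\label{secdual}

From now on we are in the setting of Theorem \ref{thplane}. Constants may depend on the model and on $t$, and $n$ is large. We use the fact that a quad has an occupied crossing in one direction or a vacant crossing in the other, but not both.

\begin{lemm}\label{lemfs}
There is $c_0>0$, and for each $t_0$ there is $n_0$, such that the following holds for either phase. If $t\le t_0$, and for some integer $n\ge n_0$ the phase joins $[-n,n]^2$ to $\partial[-2n,2n]^2$ with probability less than $c_0$, then it is subcritical.
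\end{lemm}

\noindent{\bf Proof.}
Consider the event that either there is such a crossing, or a chain of $n$ arrivals has an end within distance $1$ of $[-2n,2n]^2$. It depends only on the arrivals in $[-4n,4n]^2$, and has probability less than $2c_0$ if $n_0$ is large. Its translates by $n\Z^2$ have a fixed range of dependence, so the Peierls argument applies when $c_0$ is small.
\done

The next result will be proved in Sections \ref{secglue} and \ref{secrsw}.

\begin{prop}\label{keyprop}
Suppose the vacant phase is not subcritical at time $t$. Then for each $\rho$, the probability of a vacant horizontal crossing of $[0,\rho n]\times[0,n]$ is bounded away from zero as $n\to\infty$. Moreover, any annulus with radii $1\le n_1\le n_2$ contains a vacant circuit round its centre with probability at least $1-C(n_1/n_2)^c$.
\end{prop}

\noindent{\bf Proof of Theorem \ref{thplane}.}
By Proposition \ref{keyprop}, at every time at least one of $\pi_t(n)$ and $\pi^*_t(n)$ is at most $Cn^{-c}$. By duality, the crossing of a quad can be decided by exploring either phase. So (a) follows from (\ref{reveal}) and Theorem \ref{thfkg}.

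Call $t$ \emph{critical} if neither phase is subcritical. We show that (c) holds at every critical time, by an argument of a standard kind (compare \cite{Ta}). Fix $\rho\ge1$, and suppose that along a subsequence the probability of an occupied horizontal crossing of $[0,\rho n]\times[0,n]$ tends to zero. Fix a small $\eps>0$, and cover the bottom and top sides by boundedly many intervals of length $\eps n$. For each bottom interval $I$ and top interval $J$, the absence of a vacant path from $I$ to $J$ in the rectangle is an occupied crossing event for a quad of width $\eps n$. The intersection of these events has probability tending to zero. By repeated use of (a), so does the product of their probabilities. Hence we can choose $I,J$ that are joined by a vacant path with probability tending to $1$.

Let $v$ be an integer vector within distance $2$ of the displacement between the midpoints of $I$ and $J$. Consider the square lattice generated by $v$ and its rotation through a right angle. For each edge of this lattice, with probability $1-o(1)$, a vacant path of diameter at most $(\rho+1)n$ joins the discs of radius $2\eps n$ about its ends. By Proposition \ref{keyprop}, each vertex is surrounded by a vacant circuit between the radii $2\eps n$ and $n/3$, with probability at least $1-C\eps^c$.

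Put $n':=\lceil100\rho n\rceil$, and take a cycle of this lattice that follows $\partial[-3n'/2,3n'/2]^2$. Its number of edges is bounded in terms of $\rho$. If all the events attached to its edges and vertices occur, then no occupied path joins $[-n',n']^2$ to $\partial[-2n',2n']^2$. For small $\eps$, Lemma \ref{lemfs} then shows that the occupied phase is subcritical, which is a contradiction.

So occupied crossings of rectangles have probabilities bounded below. By (a), the same holds for occupied circuits in annuli of fixed shape. Using widely separated annuli (see Lemma \ref{lemmix} below), we obtain $\pi_t^*(n)\le Cn^{-c}$. Proposition \ref{keyprop} gives the rest of (c).

Next suppose that there are two critical times $t_1<t_2$. Let $f$ be the indicator of an occupied horizontal crossing of $[0,n]^2$, and let $F(t)$ be its mean at time $t$ in a sufficiently large window. Since $O_t$ increases with $t$, we have $c\le F(t)\le1-c$ and $\delta(f)\le Cn^{-c}$, uniformly on $[t_1,t_2]$. The derivative $F'(t)$ is the expected $\lambda$-measure of the set of particles that could be accepted at time $t$ and would create a crossing. So $\|\nabla f\|^2\le\Lambda tF'(t)$, by Lemma \ref{lemgibbs}(i). Also $\Var f\le\|f\|_{-1}\|\nabla f\|$. Proposition \ref{propneg} now gives
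\[
F(t)(1-F(t))\le C\delta(f)^{2/5}F'(t).
\]
Thus $F'\to\infty$ uniformly on $[t_1,t_2]$ as $n\to\infty$, which is impossible.

By Lemma \ref{lemfs} and the continuity of crossing probabilities in $t$, the set of times at which a given phase is subcritical is open in $[0,\infty)$. For the occupied phase it is an interval $[0,t_c)$ with $t_c>0$. For the vacant phase it is an increasing set, which is disjoint from $[0,t_c)$ by duality. So if $t_c<\infty$, then $t_c$ is critical, and the vacant phase is subcritical at all later times. At such times, almost surely, the rectangles $[0,2^{j+1}]\times[0,2^j]$ and $[0,2^j]\times[0,2^{j+1}]$ have occupied crossings the long way for all large $j$. These crossings form an unbounded component.
\done

\section{Gluing}\label{secglue}

Theorem \ref{thfkg} is of no help in proving Proposition \ref{keyprop}, since we have not yet excluded that both phases percolate. Instead we use the fact that particles can always be deleted. The lemmas below concern local events, so they may be proved in a large window.

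\begin{lemm}\label{lemmix}
For each $\beta\ge1$ there is $\alpha_0>0$ with the following property. Let $S,T$ be finite sets of cells with $\sum_{z\in T}e^{-\beta\dist(z,S)}\le\alpha_0$. Let $A$ and $B$ depend on the accepted points within distance $2$ of the centres of the cells of $S$ and $T$ respectively. Then $P[A\cap B]\ge P[A]P[B]/2$.
\end{lemm}

\noindent{\bf Proof.}
For $z\in S$ put $j(z):=\lfloor\dist(z,T)/4\rfloor$. Let $A'$ be the event that $A$ occurs and, for each $z\in S$, no chain of $j(z)$ arrivals has an end within distance $2$ of $z$. Define $B'$ symmetrically. For small $\alpha_0$, the events $A'$ and $B'$ depend on the arrivals in disjoint regions, so they are independent. By Lemma \ref{lemgibbs}(iii),
\[
1-P[A'\mid A]\le\sum_{z\in S}\eps_{j(z)}\le C\sum_{z\in S}\sum_{z'\in T}e^{-2\beta|z-z'|}\le C\alpha_0.
\]
The same bound holds for $B'$. Take $C\alpha_0\le1/4$.
\done

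Let $R$ be a rectangle and $\gamma$ a closed arc of $\partial R$. The \emph{hull} $H$ of $\gamma$ is the component of $\gamma\cup(O_t\cap R)$ that contains $\gamma$. The \emph{hull particles} are the accepted particles whose grains meet $H$. By convexity, their grains meet $R$ only in $H$. A \emph{link} is a path in $R$ that avoids the grains of all other accepted particles.

\begin{lemm}\label{lemglue}
Let $A$ be an event determined by $H$, and let $B$ be a closed interval of $\partial R$. Let $p$ be the probability that $A$ occurs and that, in an independent copy of the model, a vacant path in $R$ from $B$ comes within distance $2$ of $H$. Let $G$ be the event that there is a link from $B$ to $H$. Then $P[A\cap G]\ge cp^2$, where $c$ does not depend on $R$, $\gamma$, $A$ or $B$.
\end{lemm}

\noindent{\bf Proof.}
Let $S$ be the set of cells that meet $H$. For a cell $z$, put $d(z):=\dist(z,S)$, and let $\ell_z$ be a segment from $z$ to a nearest member of $S$. Let $U_z$ be the set of positions within distance $2$ of $\ell_z$, and $V_z$ the set of cells with centres within distance $10$ of $\ell_z$. Let $\F_z$ be generated by the hull particles and the accepted particles outside $U_z$, all with their times.

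Given the hull particles, the rest of $\eta$ has the density of Lemma \ref{lemgibbs}, restricted to configurations whose grains miss $H$. Call $U_z$ \emph{clear} if it contains no accepted particles other than hull particles. Since $r\le\Lambda$, there is a constant $\beta\ge1$ such that
\[
p_z:=P[U_z\text{ is clear}\mid\F_z]\ge ce^{-\beta d(z)/2}.
\]
Moreover $p_z$ depends only on the hull particles and the accepted points within distance $4$ of $\ell_z$. Put
\[
q_z:=e^{-\beta d(z)},\qquad w_z:=(q_z/p_z)\1\{U_z\text{ is clear}\}.
\]
Then $E[w_z\mid\F_z]=q_z$ and $w_z\le Ce^{-\beta d(z)/2}$. Fix $0<\alpha<e^{-4\beta}$ with $3\alpha\le\alpha_0$.

\emph{Step 1: exploration.} Given the value of $S$, select cells one at a time, as follows. Take the first unselected cell that meets $B$, or that contains the end of a vacant path running from $B$ in $R$ through cells already selected. If the sum of $q_z$ over the selected cells now exceeds $\alpha$, \emph{halt}. Otherwise inspect the accepted particles whose grains meet the new cell, and continue while there is a cell to select. Let $X$ be the final set of selected cells, and $D$ the event of halting. Note that $\sum_{z\in X}q_z\le2$.

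For a fixed value of $S$, the event $D$ is a disjoint union of events, each determined by the inspection of a set of cells of total weight at most $\alpha$. The event that $A$ occurs and $S$ takes this value is determined by the particles whose grains meet $S$. A vacant path from $B$ to within distance $2$ of $H$ forces the exploration to halt, since it reaches a cell with $d(z)\le4$. Applying Lemma \ref{lemmix} and summing over the values of $S$, we obtain
\begin{equation}\label{g1}
P[A\cap D]\ge p/2.
\end{equation}

\emph{Step 2: a second moment bound.} Put
\[
Y:=\sum_zw_z\1\{X\cap V_z\ne\emptyset\}.
\]
The exploration up to its first selection of a cell of $V_z$ is $\F_z$-measurable. If $y\in V_z$ then $d(z)\ge d(y)+|y-z|-20$, so
\begin{equation}\label{g2}
\sum_zq_z\1\{X\cap V_z\ne\emptyset\}\le C\sum_{y\in X}q_y\le C.
\end{equation}
Hence $EY\le C$.

Now expand $Y^2$ as a sum over pairs $z,z'$. If $V_z$ meets $V_{z'}$ and $d(z')\ge d(z)$, then $|z-z'|\le2d(z')+20$, so $w_{z'}\le Ce^{-\beta|z-z'|/4}$. Such pairs contribute at most $C\,EY$ to $E[Y^2]$. If $V_z$ and $V_{z'}$ are disjoint and $V_z$ is reached first, then conditioning on $\F_{z'}$ replaces $w_{z'}$ by $q_{z'}$. By (\ref{g2}), these pairs also contribute at most $C\,EY$. Thus $E[Y^2]\le C$.

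\emph{Step 3: clearing.} Let $\eta^z$ be the configuration obtained by deleting the particles in $U_z$ other than hull particles. It is $\F_z$-measurable, has the same hull, and equals $\eta$ when $w_z>0$. If $z\in X$ then $G$ occurs for $\eta^z$, because we can go from $B$ to the cell $z$ and then straight to $H$. Hence
\[
E[Y\1_{A\cap G}]\ge E\Big[\1_A\sum_{z\in X}q_z\Big]\ge\alpha P[A\cap D].
\]
By Cauchy--Schwarz,
\begin{equation}\label{g3}
P[A\cap G]\ge c\,P[A\cap D]^2.
\end{equation}
Together with (\ref{g1}), this proves the lemma.
\done

Let $v(a,b)$ be the infimum, over axis-parallel rectangles with sides $a$ and $b$, of the probability of a vacant crossing in the direction of the side $a$. By symmetry, $v(a-1,b+1)$ is at least this probability for any one such rectangle.

\begin{lemm}\label{lemladder}
Let $R$ be a translate of $[0,7n]^2$. With probability at least $c\,v(7n,n)^C$, there are vacant vertical crossings of the leftmost and rightmost strips of $R$ of width $n$, which are joined by a vacant path in each of the lowest and highest strips of $R$ of height $3n$.
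\end{lemm}

\noindent{\bf Proof.}
Put $p:=v(7n,n)$. Let $H$ and $H'$ be the hulls of the left and right sides. Let $A$ and $A'$ be the events that they stay at distance less than $n$ from their respective sides. Each has probability at least $p$. We run the preceding proof twice.

First take $H$ as the target, and run two explorations from the right side, one in each of the lowest and highest strips of height $n$. Let $D_1,D_2$ be the events of halting. By Lemma \ref{lemmix}, both strips have vacant horizontal crossings with probability at least $p^2/2$. The inspected cells have total weight at most $2\alpha$, so Step 1 gives $P[A\cap D_1\cap D_2]\ge p^3/4$.

In Steps 2 and 3 for either exploration, restrict $Y$ to the cells that meet its strip and have $d(z)\le\sqrt n$. The omitted cells of $X$ have total weight at most $\alpha/2$, so the argument is unchanged. The link produced lies in the corresponding strip of height $2n$; let $G_1,G_2$ be the events that such links exist. The events $D_i$ and $G_i$ for the other strip are $\F_z$-measurable for all the cells $z$ involved, so either may be included in $A$ in (\ref{g3}). Hence
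\[
P[A\cap G_1\cap G_2]\ge cP[A\cap G_1\cap D_2]^2\ge cP[A\cap D_1\cap D_2]^4\ge cp^{12}.
\]

Now take $H'$ as the target, on the event $A'$. Begin by inspecting all cells that meet the leftmost strip of width $n$. They have total weight at most $\alpha$, and they decide whether $A$ occurs. If it does, they determine $H$. In that case run two explorations starting from $H$, in the two strips of height $2n$, ignoring the grains that make up $H$. In an independent copy for which $A\cap G_1\cap G_2$ occurs, both explorations halt, because the right side is part of $H'$. The sets $U_z$ are far from $H$, so clearing them does not change $H$.

The same steps now show that, with probability at least $c(p\cdot p^{12})^4$, both $A$ and $A'$ occur, and each strip of height $3n$ contains a path from $H$ to $H'$ that is vacant apart from its ends. On $A\cap A'$ there are vacant vertical crossings running just outside $H$ and $H'$, and each of these two paths meets both crossings.
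\done

\section{Proof of Proposition \ref{keyprop}}\label{secrsw}

We use Lemma \ref{lemglue} as follows. Let $I$ and $J$ be intervals in the bottom and top sides of $R$, and let $H$ be the hull of the arc to their left. Whether a vacant path in $R$ joins $I$ to $J$ is determined by $H$. If there is one, we can choose such a path $\Gamma$ that is disjoint from $H$ and stays within distance $1$ of it. Let $B$ be an interval of the bottom side to the right of $I$. Any link from $B$ to $H$ meets $\Gamma$ before it reaches $H$. So on the event $G$, vacant paths join $B$ to both $I$ and $J$.

By Lemma \ref{lemfs} and symmetry, $[0,5n]\times[0,n]$ has a vacant vertical crossing with probability at least $c_0/4$. Put $m:=n/1000$. An \emph{arch} is a vacant path in $[-Cn,Cn]\times[0,n]$ whose ends lie on the horizontal axis, at least $m$ apart.

\emph{Step 1: there is an arch with probability at least $c$.} Choose intervals $I,J$ of length $m$ such that the event $A$, that they are joined by a vacant vertical crossing of $[0,5n]\times[0,n]$, has probability at least $c$. Take $R:=[0,11n]\times[0,n]$, and note that $A$ is determined by $H$. Let $\Gamma_1,\Gamma_2,\Gamma_3$ be independent copies of $\Gamma$ given $A$, chosen inside $[0,5n]\times[0,n]$. Write $\Gamma+u$ for the horizontal translate of $\Gamma$ by $u$.

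Suppose that for some $u\in[2m,5n]$, the paths $\Gamma_1$ and $\Gamma_2+u$ meet with probability at least $10^{-5}$. Then Lemma \ref{lemglue} with $B=I+\lceil u\rceil$ gives an arch.

Suppose not. Call $u\ge2m$ \emph{bad} for $(i,j)$ if $\Gamma_i$ meets $\Gamma_j+u$. By Markov's inequality, with probability at least $1/2$, the bad sets for $(1,2)$, $(2,3)$, $(3,2)$ and $(2,1)$ have total Lebesgue measure less than $m$. In that case every $w\ge5m$ can be written as $u+u'$ with $u,u'\ge2m$, where $u$ is not bad for $(1,2)$ and $u'$ is not bad for $(2,3)$. Then $\Gamma_2+u$ separates $\Gamma_1$ from $\Gamma_3+w$, so these two paths are disjoint. Likewise $\Gamma_3$ is disjoint from $\Gamma_1+w$. Thus any points of $\Gamma_1$ and $\Gamma_3$ at equal heights are less than $5m$ apart.

Fix a suitable value of $\Gamma_3$, and let $(g(y),y)$ be its leftmost point at height $y$. With probability at least $c$, there is a vacant vertical crossing inside the deterministic set $\{(x,y):|x-g(y)|\le5m\}$. There are now two cases.

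If $|g(y)-g(0)|<25m$ for all $y$, then $v(7n/8,n/8)\ge c$, and Lemma \ref{lemladder} gives an arch.

If $|g(y)-g(0)|\ge25m$ for some $y$, consider the resulting crossing event for the strip between heights $0$ and $y$, and its mirror image. One of the two crossings leans to the right and the other to the left. Translate them by integers so that the starting interval of the second is centred between $20m$ and $21m$ to the right of that of the first. Their end intervals are then in the opposite order, so any two such crossings meet. Again Lemma \ref{lemglue} gives an arch.

\emph{Step 2: long crossings.} There are intervals $B_1,B_2$ of length $m/10$, with $B_2$ at least $4m/5$ to the right of $B_1$, that are joined by an arch with probability at least $c$. There are also intervals $I,J$ of length $m/10$ that are joined by a vacant vertical crossing of $[0,5n]\times[0,n]$ with probability at least $c$. Translate $B_1$ and $B_2$ by an integer so that $I$ lies between them, at distance at least $m/4$ from each. Every arch from $B_1$ to $B_2$ then meets every crossing from $I$ to $J$. By Lemma \ref{lemglue}, a vacant path in the strip of height $n$ joins $B_2$ to $J$ with probability bounded below.

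We have moved the lower interval at least $m/4$ to the right and kept $J$ fixed. After repeating this a number of times that depends only on $\rho$, we obtain $v(\rho n,n+1)\ge c(\rho)$. This is the first assertion.

\emph{Step 3: circuits.} By Step 2 and Lemma \ref{lemladder}, an annulus with radii $n/2$ and $5n$ contains a vacant circuit round its centre with probability at least $c$. Take concentric annuli at the scales $100^j$. By Lemma \ref{lemmix}, each large one contains a circuit with conditional probability at least $c/2$, given that none of the smaller ones does. The second assertion follows.
\done

This completes the proof of Theorem \ref{thplane}.

\section{Proof of Theorem \ref{thneedle}}\label{secneedle}

We work on the unscaled lattice. Only the first arrival of each needle matters, so we form chains from first arrivals only. The factorial bound on chains, and hence Lemma \ref{lemfs}, then hold uniformly for $t\in[0,\infty]$. We apply the lemma to $*$-paths of vacant sites, in which diagonal steps are allowed. It suffices to show that at $t=\infty$, such a path joins $[-n,n]^2$ to $\partial[-2n,2n]^2$ with probability tending to zero. By continuity, the vacant $*$-clusters are then subcritical at some finite time, and so the occupied sites percolate at that time.

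So let $t=\infty$. Then no row or column has $k$ consecutive vacant sites. Regard sites as unit squares, and shift coordinates so that their corners are in $\Z^2$. Orient each edge between an occupied and a vacant square so that the occupied square is on its right. Join these edges into curves, turning right whenever there is a choice. After rounding the corners we obtain disjoint simple curves, called \emph{interfaces}, which no vacant $*$-path crosses.

\emph{Step 1: turning.} The following observation refines the argument of \cite{KKB}. Straight runs of an interface have fewer than $k$ edges. At a right turn, the needle that covers the corner square lies along either the incoming or the outgoing run, and extends beyond the other end of that run. The turn at that other end is therefore a left turn, and the needle covers the square diagonally opposite the vacant one there. Match the right turn to this left turn. The two runs at a left turn are perpendicular, so no left turn is matched twice.

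Hence on any stretch of an interface, right turns outnumber left turns by at most $2$. On a closed interface they do not outnumber them at all, so the vacant side is the inside.

A \emph{track} is a stretch of an interface that omits one of the four directions. Its \emph{length} is its number of edges in the direction opposite to the omitted one. Suppose that a vacant $*$-path crosses the annulus. Some interface borders its cluster within distance $k$ of its start. This interface is infinite or surrounds the path, so part of it crosses a horizontal or vertical strip of width $\lfloor n/2\rfloor$ inside $[-2n,2n]^2$.

Along this part, the number of left turns minus the number of right turns starts and ends at $0$, since the curve is simple. It never falls more than $2$ below its running maximum. So the running maximum takes at most three values, and while it is constant the curve is a track. We obtain a track in $[-2n,2n]^2$ of length at least $cn$.

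\emph{Step 2: a law of large numbers.} Consider tracks with no westward edges. They move less than $k$ vertically between successive eastward edges. Let $Y_n$ be the greatest height at which such a track from $\{0\}\times(-\infty,0]$ meets the line $x=n$. If there is no such track, or this height is less than $-3kn$, put $Y_n:=-3kn$. Then $Y_n\le2kn$, and $Y_n$ is determined by the sites in a rectangle with sides of order $n$. Put $\mu:=\liminf EY_n/n$. We claim that
\begin{equation}\label{lln}
P[Y_n>an]\to0\qquad\text{for every }a>\mu.
\end{equation}

Let $\hat Y$ equal $2km$ if a chain of $\lceil\sqrt m\rceil$ arrivals has an end meeting the rectangle for $Y_m$, and equal $Y_m$ otherwise. Then $E\hat Y=EY_m+o(1)$ as $m\to\infty$, and $\hat Y$ depends only on the arrivals within distance $C\sqrt m$ of the rectangle. Put $g:=\lceil m^{2/3}\rceil$, $y_0:=0$ and $y_{i+1}:=y_i+\hat Y_i+kg$, where $\hat Y_i$ is defined like $\hat Y$ but with the origin at $(i(m+g),y_i)$. For large $m$ the $\hat Y_i$ are independent and identically distributed. By induction, a track from the half-line meets the line $x=i(m+g)$, for $i\ge1$, only at heights at most $y_i$. Choose $m$ with $(E\hat Y+kg)/(m+g)<a$. Then (\ref{lln}) follows from the law of large numbers.

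Since $Y_n/n$ is bounded, (\ref{lln}) and the definition of $\mu$ imply that $Y_n/n\to\mu$ in probability.

\emph{Step 3: tracks cannot cross.} Suppose $\mu>-3k$. Then with probability tending to $1$, some track from the half-line ends at height $\mu n+o(n)$ on the line $x=n$. Fix $s\in[0,1]$. By (\ref{lln}), its height on the line $x=\lfloor sn\rfloor$ is at most $\mu sn+o(n)$. By (\ref{lln}) applied to the rest of the track, this height is also at least $\mu sn-o(n)$. Since tracks have bounded slope, the track stays within distance $o(n)$ of the segment from $(0,0)$ to $(n,\mu n)$.

By symmetry, with probability tending to $1$, another stretch of interface follows the perpendicular segment with the same midpoint. The two stretches must meet, and neither contains an end of the other. This is impossible for arcs of disjoint simple curves.

Thus $\mu=-3k$. For large $n$, a track of length $n$ that starts on $\{0\}\times[-n,0]$ and has no westward edges forces $Y_n\ge-2kn$. So such a track exists with probability tending to zero. The event obtained in Step 1 is covered by a bounded number of translates and rotations of events of this kind, at a scale proportional to $n$. Its probability therefore tends to zero, as required.
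\done

\end{document}
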